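\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\Walk}{\mathsf{Walk}}
\newcommand{\Explore}{\mathsf{Explore}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Beyond Wilson's Algorithm: Exact Linear-Time Sampling of\\ Forests and Random-Cluster Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be any graph with $n$ vertices and $m$ edges. We give a version of Wilson's algorithm that outputs an exactly uniform \emph{unrooted} forest of $G$. Its expected number of random walk steps is exactly $n+2m$. The one new rule is that the loop-erased walk may retract its last step.

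A depth-first version samples the random-cluster model exactly in expected time $O((n+m)/q)$, for every cluster weight $0<q\le1$ and arbitrary edge probabilities. For both algorithms we compute the generating function of the number of steps, which is independent of the output and has an exponential tail. Earlier polynomial-time samplers for general graphs rest on local-to-global spectral bounds for Markov chains. Our proofs are elementary and use no mixing estimate.

As an application, the edges in any region can be sampled exactly in time proportional to the expected volume of the components meeting it. We also approximate the number of forests of any simple graph in time $O(\varepsilon^{-2}n^2\log^4n)$, which is nearly linear in the input size for dense graphs.
\end{abstract}

\section{Introduction}

Spanning trees of a graph are counted by a determinant and can be sampled exactly by random walks. Forests, meaning arbitrary acyclic sets of edges, have been much harder to handle. Counting them is \#P-hard \cite{JVW90}, and for many years efficient approximation was known only for special classes such as dense graphs \cite{Ann94,AFW95}.

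Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV19} settled the general case, together with the random-cluster model with $q<1$. They combined log-concave polynomials (see also \cite{BH20}) with local-to-global spectral bounds. Such bounds have since become a standard tool, and Leake and Li \cite{LL26} recently gave a general Hilbert-space form of them, along with a new correlation inequality for forests. The samplers supplied by this theory are Markov chains. They are approximate, and they lose logarithmic factors both in mixing and in dynamic data structures.

\paragraph{Wilson's algorithm.}
For spanning trees there is a direct method. Wilson's algorithm \cite{Wil96} starts from a root and repeatedly attaches the loop-erasure of a random walk, run until it hits the part already built. If the walks are also killed at rate one, and each death creates a new root, the output is a uniform \emph{rooted} forest. A forest then appears with probability proportional to the product of the sizes of its trees. This bias can be exponentially large, so it cannot be removed efficiently by a rejection step at the end.

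\paragraph{Beyond Wilson's algorithm.}
We show that the bias disappears if the walk, instead of dying, retracts the last edge of its loop-erased path. It dies only when there is no edge left to retract. The resulting sampler is exact, and its expected running time is linear on every graph, with no dependence on hitting times or expansion. The idea extends to the random-cluster model with $q\le1$.

The retraction rule was suggested by an identity in \cite{LL26}, as we explain in Section~\ref{sec:overview}. That paper uses the identity to make progress on the negative correlation conjecture for forests \cite{GW04}. We do not resolve that conjecture here.

\subsection{Forests and random-cluster measures}

Let $G=(V,E)$ be a finite simple graph with $n$ vertices and $m$ edges. Given weights $\lambda_e>0$, put $\lambda^F=\prod_{e\in F}\lambda_e$. The \textbf{forest measure}, also called the arboreal gas, is
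\[
 \mu(F)=\frac{\lambda^F}{Z}\quad(F\subseteq E\text{ acyclic}),\qquad Z=\sum_{F\text{ acyclic}}\lambda^F .
\]
Isolated vertices count as trees of $F$. When $\lambda\equiv1$, the measure is uniform and $Z$ is the number of forests.

Given $p_e\in[0,1]$, let $\pi$ be the law of a set $A\subseteq E$ containing each edge $e$ independently with probability $p_e$. Let $k(A)$ be the number of components of $(V,A)$. The \textbf{random-cluster measure} with cluster weight $q>0$ is
\[
 \phi(A)=\frac{\pi(A)\,q^{k(A)}}{Y},\qquad Y=\E_\pi\, q^{k(A)} .
\]
In both models parallel edges can be merged into one weighted edge, so restricting to simple graphs loses nothing. With constant weights and $0<q\le1$, the numbers $Z$ and $Y$ give the Tutte polynomial $T_G(x,y)$, up to explicit factors, throughout the region $x>1$, $y\ge1$, $(x-1)(y-1)\le1$.

The best published bounds that we know of are the following. Building on \cite{ALOV19,CGM21}, the paper \cite{ALOVV21} samples $\mu$ within total variation distance $\varepsilon$ in time $O(m\log m\log(m/\varepsilon))$. Chen, Guo, Zhang and Zou \cite{CGZZ23} approximately sample $\phi$ for $q\le1$ in time $\widetilde O(m/\min_ep_e)$. Exact sampling of forests was studied by Dai \cite{Dai08}. The general reduction of G\"obel, Liu, Manurangsi and Pappik \cite{GLMP24} converts the Markov chains above into exact samplers with roughly quadratic running time.

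Our running times count arithmetic operations and draws of uniform random numbers at unit cost. After linear preprocessing, a weighted random neighbor can be drawn in constant time \cite{Vos91}.

\subsection{Main result: Exact sampling in linear time}

Fix an ordering of $V$, and put $d_x=1+\sum_{w\sim x}\lambda_{xw}$.

\medskip
\noindent\textbf{Algorithm 1.} Start with $X=\varnothing$ and $F=\varnothing$. While $X\ne V$, let $v$ be the first vertex outside $X$ and run the following procedure, which we call $\Walk(v,X)$.

Set $\gamma=(v)$. A \textbf{step at} the last vertex $x$ of the path $\gamma$ chooses ``retract'' with probability $1/d_x$, and chooses the neighbor $w$ with probability $\lambda_{xw}/d_x$. Make steps until the walk stops, acting as follows.
\begin{itemize}
\item \emph{Retract.} If $\gamma=(v)$, add $v$ to $X$ as a new root and stop. Otherwise delete $x$ from $\gamma$.
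\item \emph{A neighbor $w\in X$.} Append $w$ to $\gamma$, add the vertices of $\gamma$ to $X$ and its edges to $F$, and stop.
\item \emph{A neighbor $w$ on $\gamma$.} Delete all vertices of $\gamma$ after $w$.
\item \emph{Any other neighbor $w$.} Append $w$ to $\gamma$.
\end{itemize}
When $X=V$, output $F$.

\begin{theorem}\label{thm:forest}
Algorithm 1 halts almost surely, and its output has law $\mu$. Let $N_x$ be the number of steps made at $x$, let $N=\sum_xN_x$, and put $W=n+2\sum_e\lambda_e$. Then $(N_x)_{x\in V}$ is independent of the output, each $N_x$ is geometric with mean $d_x$, and
\[
 \E N=W,\qquad \Pr(N\ge t)\le 2e^{-t/(2W)} .
\]
In particular, a uniform forest is sampled in $n+2m$ steps on average.
\end{theorem}

The running time is $O(n+m+N)$, since each deletion from $\gamma$ can be charged to an earlier insertion. The independence statement means that the algorithm may be interrupted without bias. If it is cut off after $2W\log(2/\delta)$ steps, it fails with probability at most $\delta$, and otherwise its output still has law exactly $\mu$.

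Our second sampler, Algorithm 2, is stated in Section~\ref{sec:rc}. Its basic operation is an \emph{attempt} at a vertex $x$, which flips one coin for each edge at $x$.

\begin{theorem}\label{thm:rc}
Let $0<q\le1$ and let the $p_e\in[0,1]$ be arbitrary. Algorithm 2 halts almost surely, and its output has law $\phi$. Let $N_x$ be the number of attempts at $x$. Then $(N_x)_{x\in V}$ is independent of the output, and each $N_x$ is geometric with mean $1/q$. The running time is $O(N)$, where $N=\sum_x(1+\deg x)N_x$ satisfies
\[
 \E N=\frac{n+2m}{q},\qquad \Pr(N\ge t)\le2\exp\Big(-\frac{qt}{2(n+2m)}\Big).
\]
\end{theorem}

These bounds do not depend on the edge probabilities, so there is no slowdown at a phase transition.

\begin{remark}
The bounds degenerate as $\lambda\to\infty$ or $q\to0$. Thus we do not obtain linear time for spanning trees, or for connected spanning subgraphs of general graphs. For a connected plane graph, however, connected spanning subgraphs are the complements of forests of the dual. Theorem~\ref{thm:forest} therefore samples them uniformly in expected linear time.
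\end{remark}

\subsection{Application: Local sampling}

Both algorithms can be stopped as soon as the edges of interest are determined. Write $x\conn U$ for the event that the component of $x$ meets $U$. We assume that $G$ is already stored and preprocessed.

\begin{theorem}\label{thm:local}
Let $U\subseteq V$. The joint law of the edges with both ends in $U$ can be sampled exactly
\begin{enumerate}
\item under $\mu$, with expected number of steps equal to $\sum_xd_x\,\mu(x\conn U)$;
\item under $\phi$, for $0<q\le1$, in expected time $O\big(q^{-1}\sum_x(1+\deg x)\,\phi(x\conn U)\big)$.
\end{enumerate}
\end{theorem}

For fixed parameters and bounded degrees, the state of one edge can thus be sampled in constant expected time whenever the expected component sizes are bounded. The proof also gives a random walk representation of connection probabilities: $d_x\,\mu(v\conn x)$ is the expected number of steps that $\Walk(v,\varnothing)$ makes at $x$.

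\subsection{Application: Approximate counting}

An \textbf{$\varepsilon$-approximation} of a positive number is a random value that is within a factor $e^{\pm\varepsilon}$ of it with probability at least $3/4$. Simulated annealing \cite{SVV09} with the sampler of \cite{ALOVV21} approximates the number of forests in time $\widetilde O(mn/\varepsilon^2)$. We replace $m$ by $n$.

\begin{theorem}\label{thm:count}
Let $n\ge2$ and $0<\varepsilon<1$.
\begin{enumerate}
\item If $\lambda_e\le\Lambda$ for all $e$, then an $\varepsilon$-approximation of $Z$ can be computed in expected time $O_\Lambda(\varepsilon^{-2}n^2\log^4n)$.
\item If $0<q\le1$, then an $\varepsilon$-approximation of $Y$ can be computed in expected time $O(\varepsilon^{-2}n(n+m)/q)$.
\end{enumerate}
\end{theorem}

On dense graphs the first bound saves a factor of about $n$. Miao and Yin \cite{MY26} recently obtained a bound of the same form for matchings.

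\subsection{Technical Overview}\label{sec:overview}

\paragraph{Where the retraction comes from.}
This paragraph is motivation and is not used in the proofs. Let $L$ be the weighted Laplacian of $G$. A special case of the identity behind the forest inequality of \cite{LL26} is
\[
 Z=\prod_{uv\in E}\big(1-\lambda_{uv}\partial_{t_u}\partial_{t_v}\big)\det\big(\diag(t)+L\big)\Big|_{t=\one}.
\]
An equivalent fermionic formula goes back to \cite{CJSSS04}. The determinant alone counts rooted forests. In its expansion over permutations, a fixed point $x$ has weight $d_x$ and a $2$-cycle on an edge $e$ has weight $-\lambda_e^2$. The differential operator changes the latter weight to $-\lambda_e(\lambda_e+1)$ and leaves the rest alone. This suggests a loop-erased walk that crosses an edge at rate $\lambda_e$ and undoes that crossing at rate $\lambda_e+1$. The extra rate is exactly the unit in $d_x$ that was previously spent on killing.

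\paragraph{Correctness by recursive rejection.}
Both algorithms are nested rejection samplers. To find out how $v$ connects to a boundary set $X$, we temporarily add $v$ to the boundary and explore from its neighbors. We then accept or reject the result. A one-line decomposition of the partition function shows that the accepted result has the right law.

\paragraph{Running time by a ghost vertex.}
Nested rejection usually takes exponential time, so this is the main point. Add a boundary vertex $g$, joined to a vertex $x$ by an edge of small weight. Every visit to $x$ now has a small chance of selecting this edge, \emph{and once selected it is never erased}. So the probability that the edge is absent from the output is the generating function of the number of visits to $x$. But the algorithm is also correct on the enlarged graph, so we know this probability exactly. Correctness on all graphs therefore determines the running time on all graphs.

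\subsection{Acknowledgments}

Besides \cite{Wil96,LL26}, we draw on several earlier ideas. Huber \cite{Hub17} interpreted Wilson's algorithm as a recursive rejection scheme, and Marchal \cite{Mar00} found the law of its running time using determinants. With $q=0$ and a fixed root, Algorithm 2 becomes a form of the cluster-popping algorithm of Gorodezky and Pak \cite{GP14}. That algorithm was analyzed by Guo and Jerrum \cite{GJ19} and implemented by depth-first search by Guo and He \cite{GH20}. Lemma~\ref{lem:decode} extends the classical coupling of directed and undirected percolation \cite{McD80,GJ19} to keep track of all components. The estimator in Fact~\ref{fact:harmonic} is known from inverse binomial sampling \cite{vOAM20}. Ghost vertices are a standard device for external fields in statistical mechanics.

\section{Preliminaries}

\subsection{Boundary conditions}

For $X\subseteq V$, let $\mathcal F_X$ be the set of forests in which no tree contains two vertices of $X$. Put
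\[
 Z_X=\sum_{F\in\mathcal F_X}\lambda^F,\qquad \mu_X(F)=\lambda^F/Z_X\quad(F\in\mathcal F_X).
\]
Then $Z_V=1$, and $\mu_X=\mu$ when $|X|\le1$. We write $X+v$ for $X\cup\{v\}$. For $v\notin X$, a \textbf{path from $v$ to $X$} is a self-avoiding path that starts at $v$ and meets $X$ exactly in its last vertex. For such a path $\gamma$, the set $X\cup\gamma$ consists of $X$ and the vertices of $\gamma$.

\begin{lemma}\label{lem:paths}
Let $v\notin X$. The event $\{v\nconn X\}$ and the events $\{\gamma\subseteq F\}$, for paths $\gamma$ from $v$ to $X$, partition $\mathcal F_X$. Moreover,
\[
 \mu_X(v\nconn X)=\frac{Z_{X+v}}{Z_X},\qquad \mu_X(\gamma\subseteq F)=\frac{\lambda^\gamma Z_{X\cup\gamma}}{Z_X}.
\]
Given $v\nconn X$, the forest has law $\mu_{X+v}$. Given $\gamma\subseteq F$, the forest $F\setminus\gamma$ has law $\mu_{X\cup\gamma}$.
\end{lemma}

\begin{proof}
The event $\{v\nconn X\}$ is exactly $\mathcal F_{X+v}$. Outside it, the tree of $v$ contains exactly one vertex of $X$, and hence exactly one path from $v$ to $X$. If $F\in\mathcal F_X$ contains $\gamma$, deleting the edges of $\gamma$ leaves the vertices of $X\cup\gamma$ in distinct trees. Conversely, adding $\gamma$ to a forest in $\mathcal F_{X\cup\gamma}$ joins distinct trees, exactly one of which meets $X$. Thus $F\mapsto F\setminus\gamma$ is a bijection from $\{\gamma\subseteq F\}$ onto $\mathcal F_{X\cup\gamma}$, and it divides weights by $\lambda^\gamma$.
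\end{proof}

For the random-cluster model, let $k_X(A)$ be the number of components of $(V,A)$ disjoint from $X$. Put
\[
 Y_X=\E_\pi\, q^{k_X(A)},\qquad \phi_X(A)=\pi(A)q^{k_X(A)}/Y_X .
\]
Then $Y_\varnothing=Y$ and $Y_V=1$.

\subsection{Generating functions}

Let $N$ be a random variable with values in $\{0,1,2,\dots\}$. By monotone convergence,
\begin{equation}\label{eq:mean}
 \E N=\lim_{z\uparrow1}\frac{1-\E z^N}{1-z}.
\end{equation}

\begin{fact}\label{fact:tail}
Suppose that $\E z^N=1/\Phi(z)$ for $0<z\le1$, where $\Phi$ is a polynomial in $1/z$. If $\Phi\ge1/2$ on $[1,z_0]$, then $\Pr(N\ge t)\le2z_0^{-t}$.
\end{fact}

\begin{proof}
Let $\rho\ge1$ be the radius of convergence of $f(z)=\E z^N$. Then $f\Phi=1$ for $0<|z|<\rho$. Pringsheim's theorem \cite[Theorem~IV.6]{FS09} says that a power series with nonnegative coefficients and finite radius $\rho$ is singular at $z=\rho$. Since $1/\Phi$ is analytic near every point of $[1,z_0]$, we get $\rho>z_0$. Hence $\E z_0^N=1/\Phi(z_0)\le2$, and Markov's inequality applies.
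\end{proof}

Let $H_k=\sum_{i=1}^k1/i$, with $H_0=0$.

\begin{fact}\label{fact:harmonic}
Let $R$ be the number of failures before the first success in independent trials with failure probability $r<1$. Then $\E H_R=-\log(1-r)$ and $\Var H_R\le\frac74r$.
\end{fact}

\begin{proof}
We have $H_R=\sum_{k\ge1}\one_{\{R\ge k\}}/k$ and $\Pr(R\ge k)=r^k$. This gives the mean, and also
\[
 \E H_R^2=\sum_{j,k\ge1}\frac{r^{\max(j,k)}}{jk}=\sum_{k\ge1}r^k\Big(\frac1{k^2}+\frac{2H_{k-1}}k\Big).
\]
Since $\log^2(1-r)=\sum_{k\ge1}2H_{k-1}r^k/k$, the variance is $\sum_{k\ge1}r^k/k^2\le\frac74r$.
\end{proof}

\section{Recursive Rejection and the Proofs of Theorems~\ref{thm:forest} and~\ref{thm:rc}}

We treat forests first, where both parts of the argument are simplest. The random-cluster model needs one more ingredient, which is proved in Section~\ref{sec:directed}.

\subsection{Forests: Proof of Theorem~\ref{thm:forest}}

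The procedure $\Walk(v,X)$ makes sense for every $X\subsetneq V$ and $v\notin X$. Its \textbf{outcome} is either ``root'' or a path from $v$ to $X$. We split its execution into \textbf{attempts}, starting a new attempt at each step made at $v$. An attempt \textbf{succeeds} if the walk stops during it.

\begin{lemma}\label{lem:walk}
The procedure $\Walk(v,X)$ stops almost surely. Its outcome is ``root'' with probability $\mu_X(v\nconn X)$, and is the path $\gamma$ with probability $\mu_X(\gamma\subseteq F)$. Its attempts are independent trials with success probability $Z_X/(d_vZ_{X+v})$.
\end{lemma}

We deduce the theorem first and prove the lemma afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Suppose that Algorithm 1 is started from an arbitrary set $X$, with $F=\varnothing$. By Lemmas~\ref{lem:paths} and~\ref{lem:walk} and induction on $|V\setminus X|$, it halts almost surely and its output has law $\mu_X$. The case $X=\varnothing$ is the first assertion.

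\emph{The ghost identity.} Fix $z\in(0,1]^V$ and put $h_x=d_x(1/z_x-1)$. Form a graph $G^+$ by adding a vertex $g$ and, whenever $h_x>0$, an edge $xg$ of weight $h_x$. Run Algorithm 1 on $G^+$, starting from $X=\{g\}$. A step at $x$ chooses $g$ with probability $h_x/(d_x+h_x)=1-z_x$. Every other choice has $z_x$ times its probability in $G$.

If $g$ is ever chosen, an edge at $g$ enters the output immediately and stays there. The executions whose output has no edge at $g$ are therefore exactly the executions on $G$, with their probabilities multiplied by $\prod_xz_x^{N_x}$.

We also know the law of the output on $G^+$. A forest of $G^+$ consists of a forest of $G$ together with at most one edge from each of its trees $T$ to $g$. Hence the partition function of $G^+$ is $Z\,\E_\mu\prod_T(1+h(T))$, where $h(T)=\sum_{x\in T}h_x$. For each forest $F_0$ of $G$, we have now computed the probability of the output $F_0$ in two ways:
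\begin{equation}\label{eq:ghost-forest}
 \E\Big[\one_{\{F=F_0\}}\prod_xz_x^{N_x}\Big]=\frac{\mu(F_0)}{\E_\mu\prod_T(1+h(T))}.
\end{equation}

\emph{Consequences.} The right side of \eqref{eq:ghost-forest} is $\mu(F_0)$ times a function of $z$ alone, which proves independence. Summing over $F_0$ and setting $z_y=1$ for $y\ne x$ gives
\[
 \E z_x^{N_x}=\frac1{1+h_x}=\frac{z_x/d_x}{1-(1-1/d_x)z_x}.
\]
So $N_x$ is geometric with mean $d_x$, and $\E N=\sum_xd_x=W$.

Finally, take all $z_x$ equal to $z$ and write $d(T)=\sum_{x\in T}d_x$. Then $\E z^N=1/\Phi(z)$, where
\[
 \Phi(z)=\E_\mu\prod_T\big(1-(1-1/z)\,d(T)\big).
\]
For $1\le z\le z_0=(1-\frac1{2W})^{-1}$, the numbers $(1-1/z)d(T)$ are nonnegative and sum to at most $1/2$. Hence $\Phi(z)\ge1/2$, and Fact~\ref{fact:tail} gives the tail bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
We use induction on $|V\setminus X|$. Every attempt starts from the state $\gamma=(v)$, so the attempts are independent and identically distributed.

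An attempt succeeds at once if its first step retracts or chooses a vertex of $X$. Suppose instead that it chooses $w\notin X$. The part of the path after $v$ then evolves exactly as the path in $\Walk(w,X+v)$, which stops almost surely by induction. If the outcome of that walk is a path ending in $X$, the attempt succeeds, and its outcome is that path preceded by $v$. If the outcome is ``root'' or a path ending at $v$, we are back in the state $(v)$ and the attempt has failed.

Let $\gamma=(v,w,\dots)$ be a path from $v$ to $X$. By induction and Lemma~\ref{lem:paths}, one attempt produces $\gamma$ with probability
\[
 \frac{\lambda_{vw}}{d_v}\cdot\frac{\lambda^{\gamma\setminus vw}Z_{X\cup\gamma}}{Z_{X+v}}
 =\frac{Z_X}{d_vZ_{X+v}}\;\mu_X(\gamma\subseteq F).
\]
This also holds when $w\in X$, since the second factor on the left is then $1$. One attempt produces ``root'' with probability
\[
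 \frac1{d_v}=\frac{Z_X}{d_vZ_{X+v}}\;\mu_X(v\nconn X).
\]
The events on the right partition $\mathcal F_X$. So the success probability is $Z_X/(d_vZ_{X+v})>0$, and the first successful attempt has the stated law.
\end{proof}

\subsection{Counting components by directed percolation}\label{sec:directed}

Fix $X\subseteq V$. An \textbf{arc configuration} $\omega$ declares each arc $v\to w$, with $vw\in E$ and $v\notin X$, to be open or closed. Under the measure $\vec\pi$ the arcs are independent, and $v\to w$ is open with probability $p_{vw}$.

Run a depth-first search along the open arcs, treating $X$ as already visited. The search scans adjacency lists in a fixed order, and it takes its starting vertices from any fixed ordering of $V\setminus X$. Say that $u$ is \textbf{earlier} than $v\notin X$ if $u\in X$ or $u$ is discovered before $v$. Let $D(v)$ consist of $v$ and its descendants in the search. Call $v\notin X$ a \textbf{leader} if no open arc leaves $D(v)$, and let $\ell(\omega)$ be the number of leaders.

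Every vertex of $D(v)$ is reachable from $v$, and none is earlier than $v$. Every open arc leaving $D(v)$ ends at a vertex earlier than $v$. Consequently,
\begin{equation}\label{eq:leader}
 v\text{ is a leader}\iff\text{no open directed path goes from $v$ to an earlier vertex}.
\end{equation}

We turn $\omega$ into a set of edges by a breadth-first search against the direction of the arcs.

\medskip
\noindent\textbf{Decoding.} Mark the vertices of $X$ and put them in a first-in, first-out queue. Repeat the following until every vertex has been removed from the queue. If the queue is empty, mark and enqueue the earliest unmarked vertex, and call it a \textbf{seed}. Then remove the first vertex $u$ of the queue, and mark and enqueue every unmarked $w$ for which $w\to u$ is open.

Let $u_1,\dots,u_n$ be the order of removal. The result is
\[
 A(\omega)=\{u_iu_j\in E:\ i<j,\ u_j\notin X,\text{ and }u_j\to u_i\text{ is open}\}.
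\]
Given the depth-first order, decoding takes time $O(n+m)$.

\begin{lemma}\label{lem:decode}
We have $k_X(A(\omega))=\ell(\omega)$ for every $\omega$. Under $\vec\pi$, the set $A(\omega)$ contains each edge $e\not\subseteq X$ independently with probability $p_e$. In particular,
\begin{equation}\label{eq:directed}
 \E_{\vec\pi}\,q^{\ell(\omega)}=Y_X,
\end{equation}
whichever ordering of the starting vertices is used.
\end{lemma}

\begin{proof}
Divide the decoding into phases: an initial phase started by $X$, and one phase for each seed. Every vertex removed in a phase is joined to the seed of that phase, or to $X$ in the initial phase, both by an open directed path and by a path in $A(\omega)$. At the end of a phase, no open arc enters the set $M$ of removed vertices from outside. Hence no edge of $A(\omega)$ leaves $M$. It follows that $k_X(A(\omega))$ is the number of seeds.

When a seed is chosen, all earlier vertices lie in $M$, and the seed has no open path to $M$. By \eqref{eq:leader} it is a leader. Any other vertex outside $X$ has an open path to $X$ or to the seed of its phase. That seed is earlier than it, so the vertex is not a leader. This proves the first assertion.

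For the second, reveal the arcs as follows: when $u_i$ is removed, reveal all arcs incident to it, in both directions. We claim that $u_{i+1}$ is determined by the arcs revealed so far. This is clear if the queue is nonempty. Otherwise $u_{i+1}$ is the first vertex outside $M=\{u_1,\dots,u_i\}$ that the depth-first search discovers. Up to that moment the search reads only arcs with tail in $M$, which proves the claim.

Conditionally on the revealed arcs, those with both ends outside $M$ are therefore still independent with their original laws. The edges $u_{i+1}u_j$ with $j>i+1$ are read from distinct arcs of this kind. So each edge $e\not\subseteq X$ is decided exactly once, by a fresh coin of bias $p_e$. Finally, edges inside $X$ do not affect $k_X$, and \eqref{eq:directed} follows.
\end{proof}

\subsection{Random-cluster measures: Proof of Theorem~\ref{thm:rc}}\label{sec:rc}

By Lemma~\ref{lem:decode}, it suffices to sample $\omega$ with probability proportional to $\vec\pi(\omega)q^{\ell(\omega)}$. We generate the arcs during the depth-first search and pay for each leader when it is found.

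\medskip
\noindent\textbf{Algorithm 2.} Keep a list $X$, initially empty. While $X\ne V$, call $\Explore(v)$ for the first vertex $v\notin X$. Then decode the resulting arc configuration, relative to the initial list, and output $A(\omega)$.

The procedure $\Explore(v)$ repeats the following \textbf{attempt at $v$} until one succeeds.
\begin{enumerate}
\item Append $v$ to $X$. Open each arc $v\to w$ independently with probability $p_{vw}$.
\item Go through the open arcs $v\to w$ in order. Whenever $w$ is not currently in $X$, call $\Explore(w)$.
\item Let $D$ be the part of $X$ from $v$ onwards. If an open arc leaves $D$, the attempt succeeds. Otherwise it succeeds with probability $q$. On failure, delete $D$ from $X$ and forget all arcs with tail in $D$.
\end{enumerate}

For $v\notin X$, a \textbf{pattern} $\sigma$ at $(v,X)$ consists of a set $D\subseteq V\setminus X$ and the states of all arcs with tail in $D$. We require that $D$ be exactly the set of vertices reachable from $v$ by open paths avoiding $X$. A pattern determines the depth-first search from $v$, and hence the number $\ell(\sigma)$ of leaders in $D$. Let $\vec\pi(\sigma)$ be the probability of its arc states, and put $\operatorname{wt}(\sigma)=\vec\pi(\sigma)q^{\ell(\sigma)}$.

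\begin{lemma}\label{lem:explore}
When called with list $X$, the procedure $\Explore(v)$ stops almost surely. It leaves the pattern $\sigma$, with vertex set $D$, with probability $\operatorname{wt}(\sigma)Y_{X\cup D}/Y_X$. Its attempts are independent trials with success probability $Y_X/Y_{X+v}$.
\end{lemma}

Again we first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
Start the algorithm from a list $X$ with $|X|\le1$. Each arc configuration $\omega$ corresponds to exactly one sequence of patterns for the calls made by the main loop. The probabilities in Lemma~\ref{lem:explore} telescope, so $\omega$ is produced with probability $\vec\pi(\omega)q^{\ell(\omega)}/Y_X$. By Lemma~\ref{lem:decode}, the output has law $\phi_X$.

\emph{Implementation.} Store the position of each vertex in the list. Let each call return the smallest position of a head of an open arc with tail in $D$, as in Tarjan's low-point method \cite{Tar72}. An open arc leaves $D$ exactly when this number is smaller than the position of $v$. Charge each deleted vertex to the attempt that inserted it. An attempt at $x$ then costs $O(1+\deg x)$, apart from its recursive calls. Since every $N_x\ge1$, the total time including decoding is $O(N)$.

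\emph{The ghost identity.} Fix $z\in(0,1]^V$. Form $G^+$ by adding a vertex $g$ and edges $xg$ with $p_{xg}=1-z_x$. Run Algorithm 2 on $G^+$, starting from $X=(g)$. Every attempt at $x$ now flips one extra coin, for the arc $x\to g$.

Suppose that this arc is opened. It leaves the set $D$ of the current attempt at $x$, and also that of every enclosing attempt. So all of these attempts succeed. They are the only ones that could delete $x$, so the arc survives to the end. Since $g$ is removed first in the decoding, the edge $xg$ belongs to the output. The executions whose output has no edge at $g$ are therefore exactly the executions on $G$, with their probabilities multiplied by $\prod_xz_x^{N_x}$.

For a component $K$ of $(V,A)$, put $z_K=\prod_{x\in K}z_x$. This component contributes a factor $q$ if it has no edge to $g$, which happens with probability $z_K$, and a factor $1$ otherwise. The normalizing constant for $G^+$ with boundary $\{g\}$ is thus $\E_\pi\prod_K(1-z_K+qz_K)$. For each $A_0\subseteq E$ we obtain
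\begin{equation}\label{eq:ghost-rc}
 \E\Big[\one_{\{A=A_0\}}\prod_xz_x^{N_x}\Big]
 =\frac{\pi(A_0)q^{k(A_0)}\prod_xz_x}{\E_\pi\prod_K(1-z_K+qz_K)}
 =\frac{\phi(A_0)}{\E_\phi\prod_K\big(1+(z_K^{-1}-1)/q\big)}.
\end{equation}

\emph{Consequences.} The factorization in \eqref{eq:ghost-rc} proves independence. Setting $z_y=1$ for $y\ne x$ gives $\E z_x^{N_x}=qz_x/(1-(1-q)z_x)$, so $N_x$ is geometric with mean $1/q$.

Now take $z_x=z^{1+\deg x}$ and put $b(K)=\sum_{x\in K}(1+\deg x)$. Then $\E z^N=1/\Phi(z)$, where
\[
 \Phi(z)=\E_\phi\prod_K\Big(1-\frac{1-z^{-b(K)}}q\Big).
\]
If $z=e^s$ with $0\le s\le q/(2(n+2m))$, then $0\le(1-z^{-b(K)})/q\le sb(K)/q$, and these numbers sum to at most $1/2$. Fact~\ref{fact:tail} gives the tail bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:explore}]
Apply \eqref{eq:directed} with an ordering that starts at $v$, and condition on the pattern at $(v,X)$. The other arcs remain independent, and the rest of the search is a depth-first search with $X\cup D$ already visited. A second application of \eqref{eq:directed} gives
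\begin{equation}\label{eq:decomp}
 Y_X=\sum_\sigma\operatorname{wt}(\sigma)\,Y_{X\cup D}.
\end{equation}

We now use induction on $|V\setminus X|$. A failed attempt restores the list $X$, so the attempts are independent and identically distributed. A pattern $\sigma$ splits uniquely into the states $\sigma_0$ of the arcs out of $v$ and the patterns $\sigma_1,\dots,\sigma_r$ of the children $w_1,\dots,w_r$ of $v$ in the search. Here $\sigma_i$ is a pattern at $(w_i,X_{i-1})$ with vertex set $D_i$, where $X_0=X+v$ and $X_i=X_{i-1}\cup D_i$.

By induction, the probability that one attempt produces $\sigma$ and succeeds is
\[
 \vec\pi(\sigma_0)\,q^{\one\{v\text{ is a leader}\}}\prod_{i=1}^r\frac{\operatorname{wt}(\sigma_i)Y_{X_i}}{Y_{X_{i-1}}}
 =\frac{\operatorname{wt}(\sigma)\,Y_{X\cup D}}{Y_{X+v}}.
\]
By \eqref{eq:decomp}, these probabilities sum to $Y_X/Y_{X+v}>0$. Dividing by this sum gives the law of the first successful attempt.
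\end{proof}

\section{Application: Local sampling}

The ghost vertex also measures the cost of an initial part of an execution. We need the following form for forests, which allows a boundary.

\begin{lemma}\label{lem:green}
Let $X,U\subseteq V$ be disjoint. Start Algorithm 1 from $X$, with the vertices of $U$ first in the ordering, and stop as soon as all of $U$ has been added. For $x\notin X$, the expected number of steps at $x$ is $d_x\,\mu_X(x\conn U,\ x\nconn X)$.
\end{lemma}

\begin{proof}
Let $N'_x$ be this number of steps. Add a vertex $g$ with the single edge $xg$, of weight $h>0$, and start from $X+g$. Put $z=d_x/(d_x+h)$. The probability that $g$ is not chosen before we stop is $\E z^{N'_x}$.

Now continue the execution to its end. If $g$ was chosen before we stopped, then the starting vertex of that walk, which lies in $U$, is joined to $g$. If it was not, then every vertex of $U$ lay in a tree not containing $g$ when we stopped. Later walks never merge existing trees, so no vertex of $U$ is joined to $g$ in the output. By correctness on the enlarged graph,
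\[
 1-\E z^{N'_x}=\Pr(g\conn U)=\frac{h\,\mu_X(x\conn U,\ x\nconn X)}{1+h\,\mu_X(x\nconn X)}.
\]
The last equality holds because $xg$ can be added to $F\in\mathcal F_X$ exactly when $x\nconn X$. Divide by $1-z=h/(d_x+h)$, let $h\downarrow0$, and use \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Once $U\subseteq X$, Algorithm 1 adds no further edge with both ends in $U$. Part 1 is therefore Lemma~\ref{lem:green} with empty boundary.

For part 2, run Algorithm 2 with $U$ first in the ordering. Stop the main loop once the list contains $U$. Let $B$ be the list at that time and $N'_x$ the number of attempts made at $x$.

In the completed execution, $B$ is an initial segment of the depth-first order, and no open arc leaves it. So in the decoding, a vertex outside $B$ never enqueues a vertex of $B$, and no seed outside $B$ is chosen until all of $B$ is marked. The relative order of removal of the vertices of $B$ is thus the same as when we decode on $G[B]$ alone. That smaller decoding gives the correct edges inside $B\supseteq U$. The total time is $O(\sum_x(1+\deg x)N'_x)$.

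It remains to compute $\E N'_x$. Add a boundary vertex $g$ with the single edge $xg$, where $p_{xg}=1-z$. If $x\to g$ is opened before we stop, then it survives, together with the open path from $U$ to $x$ formed by the enclosing attempts. If not, no open path from $U$ reaches $g$. The component of $g$ in the output is the set of vertices with an open path to $g$, by the proof of Lemma~\ref{lem:decode}. Hence
\[
 1-\E z^{N'_x}=\Pr(g\conn U)=\frac{(1-z)\,\phi(x\conn U)}{1-z+qz}.
\]
By \eqref{eq:mean}, $\E N'_x=\phi(x\conn U)/q$.
\end{proof}

\section{Application: Approximate counting}

The success probabilities in Lemmas~\ref{lem:walk} and~\ref{lem:explore} involve ratios of partition functions, and these ratios telescope. We estimate their logarithms by counting failed attempts.

\subsection{Forests: Proof of Theorem~\ref{thm:count}(1)}

Split $V$ into the classes $\{v:2^i\le d_v<2^{i+1}\}$. Since $1\le d_v\le1+\Lambda n$, at most $J=1+\log_2(1+\Lambda n)$ classes are nonempty. List the vertices as $v_1,\dots,v_n$ by taking the classes in decreasing order of $i$, with a uniformly random order inside each class. Put $X_j=\{v_1,\dots,v_j\}$.

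Given the order, let $r_j$ be the failure probability of an attempt of $\Walk(v_j,X_{j-1})$, and let $c_j$ be the expected number of steps of this walk. Let $t_j$ be the expected number of vertices in the tree of $v_j$ under $\mu_{X_j}$. The next lemma says that a walk from a vertex of large degree may be expensive, but that its attempts rarely fail.

\begin{lemma}\label{lem:tradeoff}
For every such order and every $j$,
\[
 c_j\le2d_{v_j}t_j\qquad\text{and}\qquad r_j\le\frac{(1+\Lambda)t_j}{d_{v_j}}.
\]
Averaging over the order, $\E\sum_jt_j\le\Theta:=nJH_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:count}(1)]
By Lemma~\ref{lem:walk}, $Z_{X_{j-1}}/Z_{X_j}=d_{v_j}(1-r_j)$. Since $Z_\varnothing=Z$ and $Z_V=1$,
\[
 \log Z=\sum_{j=1}^n\big(\log d_{v_j}+\log(1-r_j)\big).
\]
Put $M=7(1+\Lambda)\Theta/\varepsilon^2$ and $M_j=\lceil M/d_{v_j}\rceil$. As $M\ge d_{v_j}$, we have $M_j\le2M/d_{v_j}$. For each $j$, make $M_j$ independent runs of $\Walk(v_j,X_{j-1})$, discarding their outcomes. Let $R_{j,a}$ be the number of failed attempts in run $a$, and define
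\[
 S=\sum_{j=1}^n\Big(\log d_{v_j}-\frac1{M_j}\sum_{a=1}^{M_j}H_{R_{j,a}}\Big).
\]
By Fact~\ref{fact:harmonic}, the conditional mean of $S$ is $\log Z$ for every order. Its variance is therefore the mean of its conditional variance, and Lemma~\ref{lem:tradeoff} gives
\[
 \Var S\le\frac74\,\E\sum_j\frac{r_j}{M_j}\le\frac74\cdot\frac{(1+\Lambda)\Theta}{M}=\frac{\varepsilon^2}4 .
\]
By Chebyshev's inequality, $e^S$ is an $\varepsilon$-approximation of $Z$. The expected number of steps is
\[
 \E\sum_jM_jc_j\le4M\Theta=O_\Lambda(\varepsilon^{-2}n^2\log^4n).
\]
This also covers the preprocessing, since $m\le n^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tradeoff}]
Write $v=v_j$. By Lemma~\ref{lem:green} with $U=\{v\}$, and then Lemma~\ref{lem:paths},
\[
 c_j=\sum_{x\notin X_{j-1}}d_x\,\mu_{X_{j-1}}(x\conn v,\ v\nconn X_{j-1})\le\sum_{x\notin X_{j-1}}d_x\,\mu_{X_j}(x\conn v).
\]
Every $x\notin X_{j-1}$ has $d_x\le2d_v$, so $c_j\le2d_vt_j$.

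An attempt fails exactly when it steps to some $w\notin X_j$ and the outcome of $\Walk(w,X_j)$ is ``root'' or a path ending at $v$. By Lemma~\ref{lem:walk},
\[
 d_vr_j=\sum_{w\sim v,\ w\notin X_j}\lambda_{vw}\big(\mu_{X_j}(w\nconn X_j)+\mu_{X_j}(w\conn v)\big).
\]
Lemma~\ref{lem:paths}, applied to the one-edge path from $w$ to $v$, shows that
\[
 \lambda_{vw}\,\mu_{X_j}(w\nconn X_j)=\mu_{X_j}(vw\in F)\le\mu_{X_j}(w\conn v).
\]
Hence $d_vr_j\le(1+\Lambda)\sum_w\mu_{X_j}(w\conn v)=(1+\Lambda)t_j$.

Finally, suppose that position $j$ is the $k$th position of its class. Given the set $X_j$, the vertex $v_j$ is uniform among the $k$ vertices of that class in $X_j$. Under $\mu_{X_j}$ these vertices lie in disjoint trees, so $\E t_j\le n/k$. Summing over $k$ and over the classes gives $\E\sum_jt_j\le nJH_n$.
\end{proof}

\subsection{Random-cluster measures: Proof of Theorem~\ref{thm:count}(2)}

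\begin{proof}
Run Algorithm 2 once. For each vertex $v$, exactly one call $\Explore(v)$ has its successful attempt retained in the final configuration $\omega$. Let $R_v$ be the number of failed attempts at $v$ in that call. The list at the start of that call is the set $X_v$ of vertices earlier than $v$, which is determined by $\omega$.

We claim that, given $\omega$, the $R_v$ are independent, and $R_v$ is distributed as the number of failures before a success of probability $s_v=Y_{X_v}/Y_{X_v+v}$. It suffices to prove the same statement for a single call, given its pattern. We use the induction from Lemma~\ref{lem:explore}. The attempts of the call are independent and identically distributed, so the number of failures has the stated law and is independent of everything that happens inside the successful attempt. Whether an attempt succeeds depends only on its pattern and on a fresh coin. Given the pattern, the recursive calls in the successful attempt are therefore independent, each conditioned only on its own pattern. The inductive hypothesis applies to them, and the claim follows.

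For every $\omega$, the product $\prod_vs_v$ telescopes to $Y_\varnothing/Y_V=Y$. By Fact~\ref{fact:harmonic}, the variable $S=-\sum_vH_{R_v}$ has conditional mean $\log Y$ and conditional variance at most $7n/4$. Thus $\E S=\log Y$ and $\Var S\le7n/4$. Average $S$ over $\lceil7n/\varepsilon^2\rceil$ independent runs and exponentiate. Chebyshev's inequality shows that the result is an $\varepsilon$-approximation of $Y$, and Theorem~\ref{thm:rc} gives the running time.
\end{proof}

\section{AI Declaration}

The results and text of this paper were produced by an AI system, starting from \cite{LL26}. No computer experiments were used, and the proofs have not yet been refereed.

\end{document}
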